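\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{rk}[thm]{Remark}
\newcommand\FK{\operatorname{FK}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\Conf{\operatorname{Conf}}
\newcommand\GL{\operatorname{GL}}
\newcommand\br{\operatorname{br}}
\newcommand\val{\operatorname{val}}
\newcommand\CC{\mathbb{C}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\NN{\mathbb{N}}
\newcommand\F{\mathcal{F}}

\title{The Betti numbers of the Fomin-Kirillov algebra $\FK(5)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all the graded Betti numbers $b_{i,j}$ of the trivial module over the Fomin-Kirillov algebra $\FK(5)$ in characteristic zero. They are given by an explicit sum over rational coweights of $E_8$, and the same formula for $G_2$ and $F_4$ gives those of $\FK(3)$ and $\FK(4)$. We deduce that $\FK(5)$ has a rational Poincar\'e series and complexity $8$, and that $b_{i,j}$ vanishes unless $i\equiv j \pmod 2$ and $j\leqslant 3i$, the last bound being sharp. On the way we prove that Chang's compactification of the Hurwitz space of quintic covers is small, which he had shown assuming a conjecture.
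\end{abstract}

\noindent\textbf{Mathematics subject classification 2020:} 16S37, 16T05, 16E05, 14M15

\noindent\textbf{Keywords:} Fomin-Kirillov algebras, minimal resolutions, Hessenberg varieties

\section{Introduction}

The \textbf{Fomin-Kirillov algebras} $\FK(n)$ are quadratic algebras that were introduced in \cite{FK} as a model for Schubert calculus. For $n=3,4,5$ they are Nichols algebras, of dimension $12$, $576$ and $8294400$ (see \cites{MS,Gr}), and it was recently proved that they are infinite dimensional for $n\geqslant 6$ (see \cites{AAHLRV,Zh}). The three finite dimensional ones are basic examples in the homological study of pointed Hopf algebras over non-abelian groups, a subject driven by the finite generation conjecture of P.~Etingof and V.~Ostrik \cite{EO}.

The cohomology of $\FK(3)$ was computed by D.~\c{S}tefan and C.~Vay \cite{SV}. For $\FK(4)$, E.~Herscovich and Z.~Li \cite{HL} built a projective resolution of the trivial module out of the Koszul complexes of four quadratic modules, with the help of GAP. By a geometric method, K.~Chang \cite{Ch} computed the part of the cohomology of a twist of $\FK(4)$ that is invariant under the symmetric group. He also set up this method for $n=5$, but there it depends on a conjecture about an Igusa zeta function. As far as we know, the results in the literature on the minimal resolution of the trivial $\FK(5)$-module concern only its linear part, that is, the quadratic dual algebra (see \cite{WZ}).

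In this article we determine the graded ranks of all the modules in that resolution. The answer is ``global'' in the sense of \cite{HL}: the Betti numbers of each degree are read off from a root system, with no reference to the previous degrees (see Theorem \ref{thm:main}). The formula is uniform for $n=3,4,5$, and it needs no new computer calculation. It implies that the Poincar\'e series is rational, that the complexity is $2$, $4$ and $8$, respectively, and it gives a parity property and the optimal vanishing line. The second result of the article is that Chang's compactification is small also for $n=5$ (see Theorem \ref{thm:small}). This provides, for quintic covers, the geometric model of the cohomology of the Nichols algebra that was sought in \cites{ETW,KS}.

Our starting point is the work of Chang, which rests in turn on a theorem of M.~Kapranov and V.~Schechtman \cite{KS}. We do not count points as in \cite{Ch}. Instead we regard the fibres of the branch map as generalized affine Springer fibres and apply the pavings of M.~Goresky, R.~Kottwitz and R.~MacPherson \cite{GKM}, together with a theorem of C.~De Concini, G.~Lusztig and C.~Procesi \cite{DLP}. What makes this work for $n=5$ is a sharp inequality between roots and weights (see Proposition \ref{prop:ineq}). The function $\delta$ in that inequality is the exponent of the monopole formula for Coulomb branches (see \cite{BFN}). Our results are additive: we describe neither the differentials of the resolution nor the Yoneda product, and we make no claim about the conjecture of \cite{EO}. For $n=5$ we express the Poincar\'e series as a finite sum of rational functions, but we do not reduce it to a single fraction.

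The article is organized as follows. Section \ref{sec:hess} is about three prehomogeneous vector spaces. We define the relevant Hessenberg varieties in Subsection \ref{sub:def}, compute their cohomology in Subsection \ref{sub:coh} and prove the inequality in Subsection \ref{sub:ineq}. In Section \ref{sec:main} we first recall what we need about Nichols algebras, and then state the main result. Its proof, in Subsection \ref{sub:proof}, relies on the study of the branch map in Subsection \ref{sub:fibres}. The appendix contains the coefficients used in the inequality, the data that make the formula explicit for $\FK(5)$, and its evaluation for $\FK(3)$.

Throughout, $\Bbbk$ is a field of characteristic zero, $\NN_0$ is the set of nonnegative integers and $n\in\{3,4,5\}$. For $x\in\mathbb{R}$ we write $x=\lfloor x\rfloor+\{x\}$ with $\lfloor x\rfloor\in\ZZ$ and $0\leqslant\{x\}<1$. Varieties are complex and their cohomology has complex coefficients.

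\section{Prehomogeneous spaces and Hessenberg varieties}
\label{sec:hess}

In this section we introduce the varieties whose cohomology will account for the Betti numbers, and we bound the numerical invariants attached to them.

\subsection{Basic definitions}
\label{sub:def}

Let $V$, $\tilde G$, $\hat G$, $r$ and $\kappa$ be given by the following table, and let $G$ be the image of $\tilde G$ in $\GL(V)$. It is a connected reductive group of rank $r$, with Lie algebra $\mathfrak{g}$.
\[
\begin{array}{c|cccccc}
n & V & \tilde G & \hat G & r & \dim V=\dim G & \kappa\\ \hline
3 & \Sym^3\CC^2 & \GL_1\times\GL_2 & G_2 & 2 & 4 & 2/3\\
4 & \CC^2\otimes\Sym^2\CC^3 & \GL_2\times\GL_3 & F_4 & 4 & 12 & 1/2\\
5 & \CC^4\otimes\Lambda^2\CC^5 & \GL_4\times\GL_5 & E_8 & 8 & 40 & 1/3
\end{array}
\]
The following properties are classical (see \cites{SK,WY,Ru}).

\begin{fact}
\label{fact:pv}
\textup{(i)} There is an irreducible polynomial $\Delta$ on $V$ such that $\Delta(gv)=\det_V(g)\Delta(v)$ for all $g\in G$. The set $V^\circ=\{\Delta\neq0\}$ is a single orbit, and its stabilizers are isomorphic to the symmetric group $\mathbb{S}_n$. In particular, the map $\mathfrak{g}\to V$, $x\mapsto xv$, is bijective for all $v\in V^\circ$.

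\textup{(ii)} The adjoint group $\hat G$ has a cocharacter $\varpi$ whose centralizer is $G$ and whose weight $1$ subspace in $\operatorname{Lie}(\hat G)$ is $V$.
\end{fact}

Let $T\subseteq G$ be the image of the diagonal matrices, $X$ its lattice of cocharacters, $\Phi$ the set of roots of $G$, and $\Psi$ the set of weights of $V$, all of which have multiplicity one. We write an element of $X_\QQ=X\otimes\QQ$ as a pair $\lambda=(a;c)$ of rational vectors, one for each factor of $\tilde G$, taken modulo the line on which all weights vanish. Then $X$ is the image of the integral vectors, and the roots are the differences $a_i-a_{i'}$ and $c_j-c_{j'}$. The weights are $a+c_j+c_k+c_l$ for $n=3$, and
\[ [i;jk]=a_i+c_j+c_k \]
for $n=4,5$, where $j\leqslant k$ if $n=4$ and $j<k$ if $n=5$. For $\lambda\in X_\QQ$ set
\begin{gather*}
m(\lambda)=\sum_{\beta\in\Psi}\beta(\lambda),\qquad
\delta(\lambda)=\sum_{\beta\in\Psi}|\beta(\lambda)|-\sum_{\alpha\in\Phi}|\alpha(\lambda)|,\\
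D(\lambda)=\sum_{\alpha\in\Phi,\ \alpha(\lambda)<0}\big\lfloor|\alpha(\lambda)|\big\rfloor-\sum_{\beta\in\Psi,\ \beta(\lambda)<0}\big\lfloor|\beta(\lambda)|\big\rfloor .
\end{gather*}
These functions are invariant under the Weyl group. Since $\Phi=-\Phi$, they satisfy
\begin{equation}
\label{eq:frac}
m(\lambda)-2D(\lambda)=\delta(\lambda)+2\sum_{\alpha(\lambda)<0}\big\{|\alpha(\lambda)|\big\}-2\sum_{\beta(\lambda)<0}\big\{|\beta(\lambda)|\big\}.
\end{equation}
We also define a rational function of a variable $q$ and of $z\in T$ by
\begin{equation}
\label{eq:F}
F_\lambda(q,z)=\prod_{\alpha\in\Phi,\ \alpha(\lambda)\in\ZZ_{<0}}\frac{1-qz^{-\alpha}}{1-z^{-\alpha}}\ \prod_{\beta\in\Psi,\ \beta(\lambda)\in\ZZ_{<0}}\frac{1-z^{-\beta}}{1-qz^{-\beta}}.
\end{equation}

Fix $v_0\in V^\circ$ and let $\Gamma\cong\mathbb{S}_n$ be its stabilizer. For each $\gamma\in\Gamma$ choose $g_\gamma\in G$ such that $\tau_\gamma=g_\gamma\gamma g_\gamma^{-1}$ lies in $T$, and set
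\[ v_\gamma=g_\gamma v_0,\qquad \Lambda_\gamma=\big\{\lambda\in X_\QQ\mid \exp(2\pi\sqrt{-1}\,\lambda)=\tau_\gamma\big\}. \]
The set $\Lambda_\gamma$ is a coset of $X$. The function $m$ takes integer values on it, because $\det_V(\gamma)=1$ by Fact \ref{fact:pv}. Let $H_\gamma$ be the identity component of the centralizer of $\tau_\gamma$ in $G$, let $W_\gamma$ be its Weyl group, which preserves $\Lambda_\gamma$, and let $V_\gamma\subseteq V$ be the subspace fixed by $\tau_\gamma$. For $\lambda\in\Lambda_\gamma$, the roots of $H_\gamma$ and the weights of $V_\gamma$ are those that take integer values on $\lambda$. Those that take values in $\NN_0$ define a parabolic subgroup $P_\lambda\subseteq H_\gamma$ and a $P_\lambda$-stable subspace $V_\lambda^+\subseteq V_\gamma$. The associated \textbf{Hessenberg variety} is
\[ Y_{\gamma,\lambda}=\big\{hP_\lambda\in H_\gamma/P_\lambda\mid h^{-1}v_\gamma\in V_\lambda^+\big\}. \]
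Up to isomorphism it depends on $\lambda$ only through the orbit $W_\gamma\lambda$.

\subsection{The cohomology of the Hessenberg varieties}
\label{sub:coh}

\begin{lem}
\label{lem:hess}
The variety $Y_{\gamma,\lambda}$ is smooth, projective and equidimensional (possibly empty), and it has no odd cohomology. The polynomial $p_{\gamma,\lambda}(q)=\sum_k\dim H^{2k}(Y_{\gamma,\lambda})\,q^k$ is given by
\begin{equation}
\label{eq:p}
p_{\gamma,\lambda}(q)=\Big[\sum_{\mu\in W_\gamma\lambda}F_\mu(q,z)\Big]_{z=1},
\end{equation}
where the sum is a power series in $q$ whose coefficients are regular functions on $T$.
\end{lem}

\begin{proof}
Write $Y=Y_{\gamma,\lambda}$, $H=H_\gamma$ and $P=P_\lambda$. The variety $Y$ is the zero locus of the section of $E=H\times_P(V_\gamma/V^+_\lambda)$ defined by $v_\gamma$. The bijection $x\mapsto xv_\gamma$ commutes with $\tau_\gamma$, so it maps $\operatorname{Lie}(H)$ onto $V_\gamma$. Hence the section is transversal to the zero section, and $Y$ is smooth of pure codimension $\operatorname{rk}E$.

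We next use \cite{DLP}, Thm.~3.9. It states that if $N$ is a nilpotent element of a reductive Lie algebra and $\tau$ is a semisimple element of the group with $\operatorname{Ad}(\tau)N\in\CC^\times N$, then the variety $\mathcal{B}_N^\tau$ of $\tau$-stable Borel subalgebras containing $N$ has no odd homology, and its even homology is spanned by algebraic cycles. We apply it in $\hat G$ to $N=v_\gamma$ and $\tau=\tau_\gamma\varpi(\xi)$, where $\xi\in\CC^\times$ is not a root of unity. The identity component of the centralizer of $\tau$ is then $H$. Let $\hat B\supseteq T$ be the Borel subgroup of $\hat G$ defined by a generic point very close to $\lambda+\eta\varpi$, for a small $\eta>0$. Then $\hat B\cap H\subseteq P$ and $\operatorname{Lie}(\hat B)\cap V_\gamma=V^+_\lambda$. The $H$-orbit of $\hat B$ is a connected component of the fixed locus of $\tau$ in the flag variety of $\hat G$. Its intersection with $\mathcal{B}_N^\tau$ is the inverse image $\tilde Y$ of $Y$ in $H/(\hat B\cap H)$. So $\tilde Y$ is open and closed in $\mathcal{B}_N^\tau$, and all its cohomology is of Hodge type $(k,k)$. As $\tilde Y\to Y$ is a flag bundle, the same holds for $Y$.

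It follows that $p_{\gamma,\lambda}(q)=\sum_k(-q)^k\chi(Y,\Omega_Y^k)$. Write $\wedge_{-q}(M)=\sum_k(-q)^k[\Lambda^kM]$ for a vector bundle $M$. The conormal sequence of $Y$ and the Koszul resolution of $\mathcal{O}_Y$ give
\[ p_{\gamma,\lambda}(q)=\chi\big(H/P,\ \wedge_{-q}(\Omega^1_{H/P})\cdot\wedge_{-1}(E^*)\cdot\wedge_{-q}(E^*)^{-1}\big) \]
as power series in $q$. This holds also when $Y$ is empty, as the Koszul complex is then exact. The class on the right is $T$-equivariant, so its Euler characteristic is the value at $z=1$ of a series of virtual characters of $T$. We compute these by the Lefschetz fixed point formula (see \cite{CG}, Section 5.11). The fixed points correspond to the elements $\mu\in W_\gamma\lambda$. At such a point the tangent space and the fibre of $E$ have as weights the roots and the elements of $\Psi$, respectively, that take negative integer values on $\mu$. Its contribution is therefore $F_\mu(q,z)$.
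\end{proof}

Let $\Sigma$ be the finite set of relatively open cones into which the hyperplanes $\alpha=0$ and $\beta=0$, for $\alpha\in\Phi$ and $\beta\in\Psi$, divide $X\otimes\mathbb{R}$. The function $\delta$ is linear on the closure of each of them.

\begin{lem}
\label{lem:cones}
Let $\gamma\in\Gamma$ and let $\sigma\in\Sigma$ meet $\Lambda_\gamma$. Then $Y_{\gamma,\lambda}$ and $m(\lambda)-2D(\lambda)-\delta(\lambda)$ are independent of $\lambda\in\sigma\cap\Lambda_\gamma$. If this variety is nonempty, then $m$ is positive on $\bar\sigma\setminus\{0\}$. In particular, for each $j$ there are only finitely many $\lambda\in\Lambda_\gamma$ with $m(\lambda)=j$ and $Y_{\gamma,\lambda}\neq\emptyset$.
\end{lem}

\begin{proof}
The signs of the numbers $\alpha(\lambda)$ and $\beta(\lambda)$, and their classes modulo $\ZZ$, are constant on $\sigma\cap\Lambda_\gamma$. Together with \eqref{eq:frac}, this gives the first claim. If $Y_{\gamma,\lambda}\neq\emptyset$, there is a vector $v\in V^\circ\cap V^+_\lambda$. Let $\rho\in X\cap\bar\sigma$ be nonzero. Every weight occurring in $v$ is nonnegative on $\rho$, so $v'=\lim_{\xi\to0}\rho(\xi)v$ exists. Since $\Delta(\rho(\xi)v)=\xi^{m(\rho)}\Delta(v)$, we get $m(\rho)\geqslant0$. If $m(\rho)=0$, then $v'$ lies in $V^\circ$ and is fixed by $\rho(\CC^\times)$, which is impossible because its stabilizer is finite. The rational cone $\bar\sigma$ is generated by such elements $\rho$, and the lemma follows.
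\end{proof}

\subsection{An inequality between roots and weights}
\label{sub:ineq}

\begin{prop}
\label{prop:ineq}
\textup{(i)} We have $\delta(\lambda)\geqslant\kappa\,m(\lambda)$ for all $\lambda\in X_\QQ$. If $n=5$ and equality holds, then $|\alpha(\lambda)|\leqslant m(\lambda)/6$ for all $\alpha\in\Phi$.

\textup{(ii)} If $\lambda\in\Lambda_\gamma$ and $Y_{\gamma,\lambda}\neq\emptyset$, then $m(\lambda)-2D(\lambda)\geqslant\delta(\lambda)\geqslant\kappa\,m(\lambda)$.

\textup{(iii)} If moreover $m(\lambda)\geqslant2$, then $m(\lambda)-2D(\lambda)\geqslant2$.
\end{prop}

\begin{proof}
(i) By invariance under the Weyl group we may assume that the vectors $a$ and $c$ are nonincreasing. Then $\sum_{\alpha\in\Phi}|\alpha(\lambda)|=2\sum_{\alpha\in\Phi^+}\alpha(\lambda)$, where $\Phi^+$ is the usual set of positive roots. Appendix \ref{app:u} lists numbers $u_\beta\in[0,1]$ that satisfy the identity of linear forms
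\begin{equation}
\label{eq:u}
\sum_{\beta\in\Psi}u_\beta\,\beta=\frac{1-\kappa}{2}\,m-\sum_{\alpha\in\Phi^+}\alpha .
\end{equation}
Consequently,
\[ \delta(\lambda)-\kappa\,m(\lambda)=\sum_{\beta\in\Psi}\Big(|\beta(\lambda)|-(1-2u_\beta)\beta(\lambda)\Big), \]
and every summand is nonnegative.

Suppose that $n=5$ and that all the summands vanish. Then $\beta(\lambda)=0$ if $0<u_\beta<1$, and $\beta(\lambda)\geqslant0$ if $u_\beta=0$. Normalize $\lambda$ so that $c_4=0$, and hence $c_3\geqslant0$. The vanishing of $[1;45]$, $[2;34]$, $[3;24]$ and $[4;14]$ gives
\[ a=(-c_5,-c_3,-c_2,-c_1),\qquad m(\lambda)=10\sum_i a_i+16\sum_j c_j=6(c_1+c_2+c_3+c_5). \]
The nonnegativity of $[3;15]$ and $[4;23]$ gives $-c_5\leqslant c_1-c_2\leqslant c_3$, and that of $[2;25]$ gives $-c_5\leqslant c_2-c_3\leqslant c_2$. So $-2c_5\leqslant c_2+c_3$. The largest value of a root on $\lambda$ is therefore
\[ a_1-a_4=c_1-c_5\leqslant c_1+c_2+c_3+c_5=m(\lambda)/6 . \]

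(ii) Choose $v\in V^\circ\cap V^+_\lambda$. Let $\mathfrak{g}_{\geqslant0}$ and $V_{\geqslant0}$ be the sums of the weight spaces of $\mathfrak{g}$ and $V$ whose weights are nonnegative on $\lambda$. The bijection $x\mapsto xv$ commutes with $\tau_\gamma$ and maps $\mathfrak{g}_{\geqslant0}$ into $V_{\geqslant0}$. It thus induces a $\tau_\gamma$-equivariant surjection $\mathfrak{g}/\mathfrak{g}_{\geqslant0}\to V/V_{\geqslant0}$. Comparing eigenspaces, we see that each class in $\QQ/\ZZ$ contains at least as many of the negative numbers $\alpha(\lambda)$ as of the negative numbers $\beta(\lambda)$, counted with multiplicity. The claim now follows from \eqref{eq:frac} and (i).

(iii) The integer $m(\lambda)-2D(\lambda)$ is positive by (ii). Suppose that it equals $1$. Then $m(\lambda)$ is odd and $3\kappa\leqslant\kappa\,m(\lambda)\leqslant\delta(\lambda)\leqslant1$. This forces $n=5$, $m(\lambda)=3$ and equality in (i). Hence $|\alpha(\lambda)|\leqslant1/2$ for all roots, so $D(\lambda)\leqslant0$ and $m(\lambda)-2D(\lambda)\geqslant3$, a contradiction.
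\end{proof}

\section{The Betti numbers of $\FK(3)$, $\FK(4)$ and $\FK(5)$}
\label{sec:main}

We now prove the main result of the article, Theorem \ref{thm:main}, by relating the varieties of the previous section to the minimal resolution of the trivial module.

\subsection{Generalities on the Fomin-Kirillov algebras}

The algebra $A=\FK(n)$ is generated over $\Bbbk$ by elements $x_{i,j}=-x_{j,i}$ of degree $1$, for distinct $i,j\in\{1,\dots,n\}$, subject to the relations
\[ x_{i,j}^2=0,\qquad x_{i,j}x_{k,l}=x_{k,l}x_{i,j},\qquad x_{i,j}x_{j,k}+x_{j,k}x_{k,i}+x_{k,i}x_{i,j}=0 \]
for distinct indices $i,j,k,l$. The $i$-th term of the minimal graded projective resolution of $\Bbbk$ is $\bigoplus_jA(-j)^{b_{i,j}}$, where the numbers $b_{i,j}=\dim\operatorname{Tor}^A_{i,j}(\Bbbk,\Bbbk)$ are the \textbf{Betti numbers} of $A$. The \textbf{Poincar\'e series} of $A$ is $\mathsf{P}(s,t)=\sum_{i,j} b_{i,j}s^it^j$. We set $b_i=\sum_jb_{i,j}$, and the \textbf{complexity} of $A$ is the least $d$ such that $b_i=O(i^{d-1})$. Since $A$ is defined over $\QQ$, we may assume that $\Bbbk=\CC$.

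Let $\mathfrak{B}_n$ be the Nichols algebra of the vector space with basis $x_g$, indexed by the transpositions $g\in\mathbb{S}_n$, and braiding $x_g\otimes x_h\mapsto-x_{ghg^{-1}}\otimes x_g$.

\begin{fact}
\label{fact:twist}
The algebras $\FK(n)$ and $\mathfrak{B}_n$ have the same Betti numbers.
\end{fact}

Indeed, $\FK(n)$ is the Nichols algebra of another braiding on the same space (see \cites{MS,Gr}). By \cite{Ve}, it is obtained from the $\mathbb{S}_n$-graded algebra $\mathfrak{B}_n$ by twisting the product with a $2$-cocycle $\phi$ of $\mathbb{S}_n$ (for $n=3$ the two algebras are isomorphic). Multiplying a tensor of degree $(g_1,\dots,g_i)$ by $\prod_{k=2}^i\phi(g_1\cdots g_{k-1},g_k)$ identifies the two bar complexes.

Let $\Sym^j(\CC)$ be the space of effective divisors of degree $j$ on $\CC$, and $\Conf^j(\CC)$ the open subset of reduced ones. The \textbf{Hurwitz space} $\operatorname{Hur}_j\to\Conf^j(\CC)$ is the finite covering given by the Hurwitz action of the braid group on $j$-tuples of transpositions of $\mathbb{S}_n$. Let $\mathcal{I}_j$ be the intersection complex on $\Sym^j(\CC)$ of the direct image of the constant sheaf under this covering. We normalize it to lie in degree $0$ on $\Conf^j(\CC)$. The following is \cite{KS}, Cor.~3.3.5, in the form stated in \cite{Ch}, Section 1.1.3.

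\begin{thm}[Kapranov-Schechtman]
\label{thm:KS}
The space $\operatorname{Ext}^{i,j}_{\mathfrak{B}_n}(\CC,\CC)$ is dual to $H^{j-i}(\Sym^j(\CC),\mathcal{I}_j)$.
\end{thm}

\subsection{The main result}

The theorem below will be proved in Subsection \ref{sub:proof}. The cosets $\Lambda_\gamma$ for $n=5$ are listed in Appendix \ref{app:cosets}.

\begin{thm}
\label{thm:main}
For $n\in\{3,4,5\}$, the Poincar\'e series of $\FK(n)$ is
\begin{equation}
\label{eq:main}
\mathsf{P}(s,t)=\sum_{\gamma\in\Gamma}\ \sum_{\lambda\in W_\gamma\backslash\Lambda_\gamma}s^{m(\lambda)-2D(\lambda)}\,t^{m(\lambda)}\Big[\sum_{\mu\in W_\gamma\lambda}F_\mu(s^2,z)\Big]_{z=1},
\end{equation}
where $F_\mu$ is the product \eqref{eq:F}. Each bracket is a polynomial in $s^2$ with nonnegative integer coefficients, and only finitely many nonzero terms contribute to each power of $t$. Moreover:
\begin{enumerate}
\item[\textup{(a)}] $b_{i,j}=0$ unless $i\equiv j\pmod 2$.
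\item[\textup{(b)}] $b_{i,j}=0$ unless $i\leqslant j\leqslant i/\kappa$, where $1/\kappa=3/2,\,2,\,3$ for $n=3,4,5$. For every $k\geqslant1$ we have $b_{4k,4k/\kappa}\neq0$.
\item[\textup{(c)}] $\mathsf{P}(s,t)$ is a rational function, with a denominator that is a product of factors $1-s^{\delta(\rho)}t^{m(\rho)}$, where $\rho\in X$ generates a ray of $\Sigma$.
\item[\textup{(d)}] For large $i$, the number $b_i$ is a quasi-polynomial in $i$ of degree $r-1$. Thus $\FK(3)$, $\FK(4)$ and $\FK(5)$ have complexity $2$, $4$ and $8$.
\end{enumerate}
\end{thm}

\begin{cor}
The total number of syzygies of $\FK(5)$ in each internal degree is given by
\[ \mathsf{P}(1,t)=\frac{(1+t)^{10}}{(1-t^4)^4(1+t^5)^2(1-t^6)^4}=1+10t+45t^2+120t^3+214t^4+290t^5+374t^6+\cdots. \]
\end{cor}

\begin{proof}
The Hilbert series of $\FK(5)$ is $h(t)=(1-t^4)^4(1-t^5)^2(1-t^6)^4/(1-t)^{10}$ (see \cite{FK}). We have $\mathsf{P}(-1,t)h(t)=1$, and (a) gives $\mathsf{P}(1,t)=\mathsf{P}(-1,-t)$.
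\end{proof}

\begin{rk}
The resolving quiver of $\FK(4)$ in \cite{HL} has an arrow of bidegree $(5,8)$ starting at the trivial module. Since $b_{5,8}=0$ by \textup{(a)}, the resolution constructed there is not minimal.
\end{rk}

\subsection{The fibres of the branch map}
\label{sub:fibres}

We recall the construction of \cite{Ch}. Let $\mathcal{C}_\ell$ be the projective line with an orbifold point of order $\ell\geqslant1$ at $\infty$. Consider the representable morphisms $f$ from some $\mathcal{C}_\ell$ to the quotient stack $[V/G]$ that send $\infty$ into $[V^\circ/G]=B\Gamma$. The pullback under $f$ of the divisor $\Delta=0$ is an effective divisor $\br(f)$ on $\CC$, and $f$ defines a $\Gamma$-torsor away from it. A \textbf{marking} of $f$ is a trivialization of this torsor at the origin of the standard chart of $\mathcal{C}_\ell$ around $\infty$. Let $\mathcal{R}_j$ be the stack of marked morphisms with $\deg\br(f)=j$. Its points have no nontrivial automorphisms, because of the marking. We use the following results of \cite{Ch}, summarized in Sections 1.1.1 and 1.1.3 there, which hold unconditionally for $n=3,4,5$.

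\begin{fact}
\label{fact:chang}
The space $\mathcal{R}_j$ is smooth of pure dimension $j$, and the \textbf{branch map} $\br:\mathcal{R}_j\to\Sym^j(\CC)$ is proper. Its restriction over $\Conf^j(\CC)$ is the covering $\operatorname{Hur}_j\to\Conf^j(\CC)$.
\end{fact}

Let $K=\CC(\!(\epsilon)\!)$ and $O=\CC[\![\epsilon]\!]$. For $\gamma\in\Gamma$ choose $\nu\in\Lambda_\gamma$. The weights occurring in $v_\gamma$ take integer values on $\nu$, so $w_\gamma=\epsilon^\nu v_\gamma$ is an element of $V(K)$. We define a closed subset of the affine Grassmannian by
\[ \F_\gamma(j)=\big\{gG(O)\in G(K)/G(O)\mid g^{-1}w_\gamma\in V(O),\ \val\Delta(g^{-1}w_\gamma)=j\big\}. \]

\begin{lem}
\label{lem:paving}
The set $\F_\gamma(j)$ is a projective variety with no odd cohomology, and
\begin{equation}
\label{eq:fibre}
\sum_k\dim H^k(\F_\gamma(j))\,s^{j-k}=\sum_{\lambda\in W_\gamma\backslash\Lambda_\gamma,\ m(\lambda)=j}s^{j-2D(\lambda)}\,p_{\gamma,\lambda}(s^2).
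\end{equation}
If it is nonempty, then it is finite for $j=1$, and $2\dim\F_\gamma(j)\leqslant j-2$ for $j\geqslant2$.
\end{lem}

\begin{proof}
We apply \cite{GKM}, Section 3, to the point $x=-\nu$ of the standard apartment, with the parameters called $s$ and $t$ there equal to zero. The hypothesis required is that $w_\gamma$ lie in the Moy-Prasad lattice of depth $0$ at $x$, and that its leading term $\bar w\in V$ be good. This means that no nonzero unstable vector of $V^*$ vanishes on $\mathfrak{g}\bar w$. In our case $w_\gamma$ is homogeneous of depth $0$ and $\bar w=v_\gamma$, which is good because $\mathfrak{g}v_\gamma=V$.

The parahoric subgroup $\mathbf{G}_x$ has reductive quotient $H_\gamma$. Its orbits on $G(K)/G(O)$ are those of the points $\epsilon^\mu$ with $\mu\in X$, and $\mu\mapsto\lambda=\nu-\mu$ induces a bijection between these orbits and $W_\gamma\backslash\Lambda_\gamma$. Let $S_\lambda$ be the subset of the corresponding orbit defined by $g^{-1}w_\gamma\in V(O)$. The result of \cite{GKM} is that $S_\lambda$ is an iterated affine space bundle over $Y_{\gamma,\lambda}$, and that, if nonempty, it has pure dimension
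\[ \#\{(\alpha,k)\in\Phi\times\ZZ\mid\alpha(\nu)\leqslant k<\alpha(\mu)\}-\#\{(\beta,k)\in\Psi\times\ZZ\mid\beta(\nu)\leqslant k<\beta(\mu)\}. \]
Since $\alpha(\mu)$ and $\beta(\mu)$ are integers, this number is $D(\lambda)$. The character $\det_V$ takes unit values on $\mathbf{G}_x$, so on $S_\lambda$ we have $\val\Delta(g^{-1}w_\gamma)=m(\nu)-m(\mu)=m(\lambda)$.

Hence $\F_\gamma(j)$ is the union of the sets $S_\lambda$ with $m(\lambda)=j$. By Lemma \ref{lem:cones} only finitely many of them are nonempty, so $\F_\gamma(j)$ is projective. The bounds on its dimension follow from Proposition \ref{prop:ineq}, (ii) and (iii). Finally, Poincar\'e duality on $S_\lambda$ gives
\[ H^k_c(S_\lambda)\cong H^{2D(\lambda)-k}(S_\lambda)^*\cong H^{2D(\lambda)-k}(Y_{\gamma,\lambda})^*, \]
which vanishes for odd $k$ by Lemma \ref{lem:hess}. The closure order on the orbits provides a filtration of $\F_\gamma(j)$ by closed subsets whose successive differences are the $S_\lambda$. All the connecting maps in compactly supported cohomology vanish by parity, and \eqref{eq:fibre} follows.
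\end{proof}

\begin{lem}
\label{lem:gluing}
The fibre of $\br$ over a divisor $\sum_kj_k[p_k]$, with distinct $p_k\in\CC$, is homeomorphic to a finite disjoint union of products $\prod_k\F_{\gamma_k}(j_k)$. The fibre over $j[0]$ is homeomorphic to $\bigsqcup_{\gamma\in\Gamma}\F_\gamma(j)$.
\end{lem}

\begin{proof}
Let $e$ be the order of $\gamma$. The element $\epsilon^\nu g_\gamma$ of $G(K(\epsilon^{1/e}))$ carries $v_0$ to $w_\gamma$, and the standard generator of the Galois group multiplies it on the right by $\gamma$. So the trivial $G$-torsor on $\operatorname{Spec}K$, together with the section $w_\gamma$, is the $K$-point of $[V^\circ/G]=B\Gamma$ with monodromy $\gamma$. An extension of this point to a morphism $\operatorname{Spec}O\to[V/G]$ is the same as a coset $gG(O)$ with $g^{-1}w_\gamma\in V(O)$. The multiplicity of the divisor $\Delta=0$ along it is $\val\Delta(g^{-1}w_\gamma)$.

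A point of the fibre restricts to a marked $\Gamma$-torsor on the complement of the points $p_k$ in $\mathcal{C}_\ell$. Here $\ell$ is the order of the monodromy at $\infty$, by representability. There are finitely many such marked torsors, and they have no nontrivial automorphisms. Fix one, and identify its restriction to the punctured formal disc at $p_k$ with the $K$-point above, for a suitable $\gamma_k\in\Gamma$. By the gluing theorem of \cite{BL}, its extensions to $\mathcal{C}_\ell$ with the prescribed branch divisor are parametrized by $\prod_k\F_{\gamma_k}(j_k)$. Gluing in families, we obtain a bijective morphism from the disjoint union of these products onto the fibre. It is a homeomorphism because its source is compact and its target is Hausdorff. For the single point $0$, the marked torsors are classified by their monodromy, which is an arbitrary element of $\Gamma$.
\end{proof}

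For $n=3,4$ the next result is due to Chang. For $n=5$ he deduced it from a conjecture on the Igusa zeta function of $V$.

\begin{thm}
\label{thm:small}
For $n\in\{3,4,5\}$ and all $j$, the map $\br:\mathcal{R}_j\to\Sym^j(\CC)$ is small and $\operatorname{Hur}_j$ is dense in $\mathcal{R}_j$. In consequence, $R\br_*\CC\cong\mathcal{I}_j$.
\end{thm}

\begin{proof}
The stratum of divisors with multiplicities $j_1,j_2,\dots$ has codimension $\sum_k(j_k-1)$. By Lemmas \ref{lem:paving} and \ref{lem:gluing}, twice the dimension of a fibre over it is at most $\sum_{k:\,j_k\geqslant2}(j_k-2)$. This is strictly less than the codimension unless all $j_k$ equal $1$. So $\br$ is small, and the complement of $\operatorname{Hur}_j$ has dimension less than $j$. Density follows because $\mathcal{R}_j$ has pure dimension $j$.

The complex $R\br_*\CC[j]$ is self-dual by Fact \ref{fact:chang}. By proper base change and smallness it satisfies the strict support condition outside $\Conf^j(\CC)$. It is therefore the intermediate extension of its restriction to $\Conf^j(\CC)$.
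\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
\label{sub:proof}

The complex $\mathcal{I}_j$ is constructible for the stratification by multiplicities. This stratification is preserved by the scaling action, which contracts $\Sym^j(\CC)$ to $j[0]$. Hence the cohomology of $\Sym^j(\CC)$ with coefficients in $\mathcal{I}_j$ is that of the stalk at $j[0]$. By Theorem \ref{thm:small} and proper base change, it is the cohomology of $\br^{-1}(j[0])$. Fact \ref{fact:twist}, Theorem \ref{thm:KS} and Lemma \ref{lem:gluing} now give
\[ b_{i,j}=\sum_{\gamma\in\Gamma}\dim H^{j-i}(\F_\gamma(j)). \]
Together with \eqref{eq:fibre}, this yields
\begin{equation}
\label{eq:sum}
\mathsf{P}(s,t)=\sum_{\gamma\in\Gamma}\ \sum_{\lambda\in W_\gamma\backslash\Lambda_\gamma}s^{m(\lambda)-2D(\lambda)}\,t^{m(\lambda)}\,p_{\gamma,\lambda}(s^2),
\end{equation}
which is \eqref{eq:main} by Lemma \ref{lem:hess}. The finiteness claim is in Lemma \ref{lem:cones}, and (a) is clear from \eqref{eq:sum}.

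The inequality $i\leqslant j$ in (b) holds for every connected graded algebra, and $i\geqslant\kappa j$ follows from Proposition \ref{prop:ineq}, (ii). For sharpness we take $\gamma=1$ and the multiples $k\lambda$ of
\[ \lambda=(0;1,0),\qquad\lambda=(0,0;1,0,0),\qquad\lambda=(0,0,-1,-1;1,1,0,0,0) \]
for $n=3,4,5$, respectively. The pair $(m(k\lambda),D(k\lambda))$ is $(6k,k)$, $(8k,2k)$ and $(12k,4k)$, so $m(k\lambda)-2D(k\lambda)=4k$ in each case. It remains to see that $Y_{1,k\lambda}=Y_{1,\lambda}$ is nonempty. In the first two cases no weight is negative on $\lambda$, and this is obvious. In the third case the negative weights are the $[i;jl]$ with $i\in\{3,4\}$ and $j,l\in\{3,4,5\}$. It therefore suffices to show that any two alternating forms on a $5$-dimensional space vanish on a common $3$-dimensional subspace. More generally, two alternating forms in dimension $2d+1$ vanish on a common subspace of dimension $d+1$. To see this, take a line in the kernel of the first form and a hyperplane that contains it and is orthogonal to it for the second form, and apply induction to their quotient.

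To prove (c), represent each $W_\gamma$-orbit by its $H_\gamma$-dominant element. The dominant chamber is a union of cones of $\Sigma$. By Lemma \ref{lem:cones}, the series \eqref{eq:sum} is thus a finite sum of terms
\[ s^{d}\,p(s^2)\sum_{\lambda\in\sigma\cap\Lambda_\gamma}s^{\delta(\lambda)}t^{m(\lambda)}, \]
where $d\in\QQ$ is a constant, $p$ is a nonzero polynomial with nonnegative coefficients, and $\sigma\in\Sigma$ is a cone such that $m>0$ on $\bar\sigma\setminus\{0\}$. Both $\delta$ and $m$ are linear on $\bar\sigma$. Subdividing $\sigma$ into simplicial cones spanned by its rays shows that each term is rational, with a denominator as stated.

Finally, the rays $\rho$ that occur satisfy $\delta(\rho)\geqslant\kappa\,m(\rho)>0$. So $\mathsf{P}(s,1)$ is a rational function whose poles are roots of unity, and $b_i$ is a quasi-polynomial for large $i$. Set $N(x)=\sum_{j\leqslant x}\sum_ib_{i,j}$. The previous decomposition gives $N(x)=O(x^r)$. The regular dominant $\lambda$ on which all weights are positive form a nonempty open cone, and for its lattice points $Y_{1,\lambda}$ is the whole flag variety of $G$. Hence $N(x)$ is also bounded below by a positive multiple of $x^r$. By (b) we have $N(x)\leqslant\sum_{i\leqslant x}b_i\leqslant N(x/\kappa)$. As $b_i\geqslant0$, the quasi-polynomial has degree $r-1$. This proves (d). \qed

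\appendix

\section{Some computations}

All the computations in this appendix can be checked by hand.

\subsection{The coefficients $u_\beta$}
\label{app:u}

We list the nonzero coefficients in \eqref{eq:u}.

For $n=3$ we have $m=4a+6(c_1+c_2)$, and the right-hand side of \eqref{eq:u} is $\frac23a+2c_2$. We take $u_\beta=2/3$ for $\beta=a+3c_2$.

For $n=4$ we have $m=6\sum_i a_i+8\sum_j c_j$, and the right-hand side is $\frac12a_1+\frac52a_2+2c_2+4c_3$. We take $u_\beta=1$ for $[2;23]$ and $[2;33]$, and $u_\beta=1/2$ for $[1;33]$ and $[2;22]$.

For $n=5$ we have $m=10\sum_i a_i+16\sum_j c_j$, and the sum of the positive roots is $3a_1+a_2-a_3-3a_4+4c_1+2c_2-2c_4-4c_5$. The right-hand side is therefore
\[ \tfrac13\big(a_1+7a_2+13a_3+19a_4+4c_1+10c_2+16c_3+22c_4+28c_5\big). \]
The following table gives $3u_\beta$ for $\beta=[i;jk]$.
\[
\begin{array}{c|cccccccccc}
i\ \backslash\ jk&12&13&14&15&23&24&25&34&35&45\\ \hline
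1&0&0&0&0&0&0&0&0&0&1\\
2&0&0&0&0&0&0&0&1&3&3\\
3&0&0&0&0&0&1&3&3&3&3\\
4&0&0&1&3&0&3&3&3&3&3
\end{array}
\]
The row sums are $1,7,13,19$. The sums over the columns containing the index $1,\dots,5$ are $4,10,16,22,28$, as required.

\subsection{The cosets $\Lambda_\gamma$ for $\FK(5)$}
\label{app:cosets}

The group $\Gamma\cong\mathbb{S}_5$ acts projectively on $\CC^4$ and $\CC^5$ through the split quintic algebra and its sextic resolvent, both taken modulo scalars (see \cite{Bh}). These are the standard representation $U_4$ and the nontrivial summand $U_5$ of the transitive permutation representation on six letters. Two lifts of this projective action to $G$ differ by a character of $\Gamma$. Now $\Lambda^2U_5$ is the sum of $U_4\otimes\operatorname{sgn}$ and the irreducible representation of dimension $6$. Since $\Gamma$ fixes $v_0$, it must act on $V$ as $(U_4\otimes\operatorname{sgn})\otimes\Lambda^2U_5$. Taking logarithms of eigenvalues, we find that we may choose $\Lambda_\gamma=(a;c)+X$ as follows.
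\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
\gamma&\text{size of the class}&a&c\\ \hline
1&1&(0,0,0,0)&(0,0,0,0,0)\\
(12)&10&\frac12(1,1,1,0)&\frac12(1,1,1,0,0)\\
(12)(34)&15&\frac12(1,1,0,0)&\frac12(1,1,0,0,0)\\
(123)&20&\frac13(2,1,0,0)&\frac13(2,2,1,1,0)\\
(123)(45)&20&\frac16(5,3,1,0)&\frac16(5,4,3,2,1)\\
(1234)&30&\frac14(3,2,1,0)&\frac14(3,2,1,0,0)\\
(12345)&24&\frac15(4,3,2,1)&\frac15(4,3,2,1,0)
\end{array}
\]
The group $W_\gamma$ consists of the permutations of the entries of $a$ and of $c$ that preserve them modulo $\ZZ$.

\subsection{The Poincar\'e series of $\FK(3)$}

As a check, we evaluate \eqref{eq:sum} for $n=3$. Set $x=st$ and $y=s^4t^6$. Write $\beta_k=a+(3-k)c_1+kc_2$ for $k=0,1,2,3$ and $\alpha=c_1-c_2$, so that $m=4\beta_3+6\alpha$.

For $\gamma=1$ we may assume that $\alpha\geqslant0$. The Hessenberg variety is a point if $\alpha=0$ and $\beta_3\geqslant0$. It is a projective line if $\alpha>0$ and $\beta_3\geqslant0$, it consists of three points if $\beta_3<0\leqslant\beta_2$, and it is empty otherwise. The contribution is
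\[ \frac1{1-x^4}+\frac{y(1+s^2)}{(1-x^4)(1-y)}+\frac{3x^2}{(1-x^2)(1-y)}=\frac{(1+x^2)^2}{(1-x^2)(1-y)}. \]
For $\gamma\neq1$ we have $H_\gamma=T$, and the Hessenberg variety is a point or empty. For a transposition, the nonempty ones are indexed by $\beta_0,\beta_2\in\NN_0$ with $\beta_0-\beta_2$ odd, and they contribute $(x+x^3)/((1-x^2)(1-y))$. For a $3$-cycle they are indexed by $\beta_0,\beta_3\in\NN_0$ with $\beta_0-\beta_3\equiv1\pmod3$, and they contribute $x^2/((1-x^2)(1-y))$. Summing over the six elements of $\Gamma$, we get
\[ \mathsf{P}(s,t)=\frac{(1+st)(1+st+s^2t^2)}{(1-st)(1-s^4t^6)}. \]
This agrees with \cite{SV}, where the Yoneda algebra of $\FK(3)$ is shown to be a polynomial algebra over the quadratic dual in one variable of bidegree $(4,6)$.

\providecommand{\bysame}{}
\begin{thebibliography}{99}

\bibitem{AAHLRV} N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher and L. Vendramin, \emph{Higher Fomin-Kirillov algebras are infinite-dimensional}, arXiv:2610.10144.

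\bibitem{BL} A. Beauville and Y. Laszlo, \emph{Un lemme de descente}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995), 335--340.

\bibitem{Bh} M. Bhargava, \emph{Higher composition laws IV: The parametrization of quintic rings}, Ann. of Math. 167 (2008), 53--94.

\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of $3$-dimensional $\mathcal{N}=4$ gauge theories, II}, arXiv:1601.03586.

\bibitem{Ch} K. Chang, \emph{Hurwitz spaces, Nichols algebras, and Igusa zeta functions}, arXiv:2306.10446.

\bibitem{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem{DLP} C. De Concini, G. Lusztig and C. Procesi, \emph{Homology of the zero-set of a nilpotent vector field on a flag manifold}, J. Amer. Math. Soc. 1 (1988), 15--34.

\bibitem{ETW} J. S. Ellenberg, T. Tran and C. Westerland, \emph{Fox-Neuwirth-Fuks cells, quantum shuffle algebras, and Malle's conjecture for function fields}, arXiv:1701.04541.

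\bibitem{EO} P. Etingof and V. Ostrik, \emph{Finite tensor categories}, Mosc. Math. J. 4 (2004), 627--654.

\bibitem{FK} S. Fomin and A. N. Kirillov, \emph{Quadratic algebras, Dunkl elements, and Schubert calculus}, Advances in geometry, Progr. Math. 172, Birkh\"auser, 1999, 147--182.

\bibitem{GKM} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006), 130--146. We follow the numbering of arXiv:math/0305141.

\bibitem{Gr} M. Gra\~na, \emph{Nichols algebras of non-abelian group type: zoo examples}, \texttt{http://mate.dm.uba.ar/\textasciitilde lvendram/zoo/}.

\bibitem{HL} E. Herscovich and Z. Li, \emph{A projective resolution for the Fomin-Kirillov algebra $\FK(4)$}, arXiv preprint, 2023.

\bibitem{KS} M. Kapranov and V. Schechtman, \emph{Shuffle algebras and perverse sheaves}, arXiv:1904.09325.

\bibitem{MS} A. Milinski and H.-J. Schneider, \emph{Pointed indecomposable Hopf algebras over Coxeter groups}, Contemp. Math. 267 (2000), 215--236.

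\bibitem{Ru} H. Rubenthaler, \emph{Espaces pr\'ehomog\`enes de type parabolique}, Lectures in Math., Kyoto Univ. 14 (1982), 189--221.

\bibitem{SK} M. Sato and T. Kimura, \emph{A classification of irreducible prehomogeneous vector spaces and their relative invariants}, Nagoya Math. J. 65 (1977), 1--155.

\bibitem{SV} D. \c{S}tefan and C. Vay, \emph{The cohomology ring of the 12-dimensional Fomin-Kirillov algebra}, Adv. Math. 291 (2016), 584--620.

\bibitem{Ve} L. Vendramin, \emph{Nichols algebras associated to the transpositions of the symmetric group are twist-equivalent}, Proc. Amer. Math. Soc. 140 (2012), 3715--3723.

\bibitem{WZ} C. Walton and J. J. Zhang, \emph{On the quadratic dual of the Fomin-Kirillov algebras}, Trans. Amer. Math. Soc. 372 (2019), 3921--3945.

\bibitem{WY} D. J. Wright and A. Yukie, \emph{Prehomogeneous vector spaces and field extensions}, Invent. Math. 110 (1992), 283--314.

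\bibitem{Zh} Y. Zhang, \emph{On the Fomin-Kirillov algebras}, arXiv:2610.20033.

\end{thebibliography}

\end{document}
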